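\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Cr}{C^*_r}
\newcommand{\PD}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ol}{\overline}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Duals of reduced group C*-algebras]{The matrix ordered dual of the reduced C*-algebra of a hyperbolic group}
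\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bidual of the reduced C*-algebra of a hyperbolic group is the direct sum of the group von Neumann algebra and an injective von Neumann algebra. In particular, up to quasi-equivalence, the regular representation is the only non-injective factor representation of $\Cr(\F_2)$. The result holds for all weakly amenable bi-exact groups, and has a version relative to a family of subgroups. As applications, we obtain an Arveson extension theorem, with an arbitrary von Neumann algebra as target, for completely positive maps which are singular with respect to the trace, and we identify the matrix ordered dual of $\Cr(\F_n)$ with $L(\F_n)_*\oplus_1\mathcal{O}_2^*$. This gives a non-nuclear C*-algebra whose dual has the metric, and even the completely contractive, approximation property.
\end{abstract}

\maketitle

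\section{Introduction}

The theory of operator systems rests on Arveson's theorem \cite{Arveson} that completely positive maps into $B(H)$ extend to larger domains. By the work of Connes, Effros-Lance and Choi-Effros \cite{Connes, EffrosLance, CE77, CE78}, a C*-algebra $A$ is nuclear exactly when every von Neumann algebra $\pi(A)''$ shares this property of $B(H)$, that is, when $A^{**}$ is injective. This condition can be read from the matrix ordered dual of $A$: it holds if and only if the identity of $A^*$ is a pointwise limit of completely positive contractions of finite rank.

Russell \cite{Russell} used matrix gauges to carry Arveson's theorem over to non-unital operator systems, and to describe the dual of an operator system as a \emph{noncommutative base space}. The duality theory has been developed further by Ng \cite{Ng}, Humeniuk-Kennedy-Manor \cite{HKM} and Blecher-Hay \cite{BlecherHay}. These results explain what kind of object a dual is. They leave open the problem of identifying the dual of a given non-nuclear algebra, and of saying where in it injectivity fails.

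The basic test case is the reduced C*-algebra $\Cr(\F_2)$ of the free group. Its regular representation is not injective. Many other representations have been studied, notably those arising from boundaries \cite{CowlingSteger, BaderMuchnik}, but the class of all representations is unclassifiable. By Glimm's theorem \cite{Glimm}, a separable C*-algebra with one factor representation that is not of type I has a continuum of them. One might expect non-injective representations to proliferate in the same way. In this paper, we show that they do not.

\begin{theorem}\label{thm: A}
Let $\Gamma$ be a hyperbolic group or, more generally, a countable weakly amenable bi-exact group. Then every representation of $\Cr(\Gamma)$ which is disjoint from the regular representation generates an injective von Neumann algebra. That is,
\[ \Cr(\Gamma)^{**}=L(\Gamma)\oplus N \quad\text{with $N$ injective.} \]
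\end{theorem}

\noindent Thus $\Cr(\F_2)$ has exactly one non-injective factor representation, up to quasi-equivalence, and all of its factor representations of type $\mathrm{II}_\infty$ or $\mathrm{III}$ are hyperfinite. We also prove a version for groups which are bi-exact relative to a family of subgroups (Theorem \ref{thm: main}). There the non-injective representations are accounted for by induction from those subgroups.

Our first application locates the obstruction to extending completely positive maps.

\begin{theorem}\label{thm: B}
Let $\Gamma$ be as in Theorem \ref{thm: A} and let $P$ be any von Neumann algebra. Every completely positive map $\Cr(\Gamma)\to P$ is the sum of a completely positive map which extends normally to $L(\Gamma)$ and a map which has a completely positive $P$-valued extension to every operator system containing $\Cr(\Gamma)$.
\end{theorem}

Our second application computes the dual. Here $\mathcal{O}_2$ denotes the Cuntz algebra.

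\begin{theorem}\label{thm: C}
Let $2\le n<\infty$. As a noncommutative base space,
\[ \Cr(\F_n)^*\cong L(\F_n)_*\oplus_1\mathcal{O}_2^*. \]
This space has the completely contractive approximation property, although $\Cr(\F_n)$ is not nuclear.
\end{theorem}

\noindent Haagerup \cite{Haagerup} proved that $\Cr(\F_n)$ and $L(\F_n)_*$ have the metric approximation property. His approximating maps are finitely supported multipliers, and these send all of $\Cr(\F_n)^*$ into the summand $L(\F_n)_*$, so they cannot approximate the identity of the dual. We know of no earlier example of a non-nuclear C*-algebra whose dual has the approximation property. We also show that the approximations can be chosen to preserve the matrix base up to any prescribed level. So every matrix level is needed in the dual characterization of nuclearity.

The proof draws on three bodies of earlier work. The estimate in Proposition \ref{prop: comparison} adapts Pisier's interpolation argument \cite{Pisier95}. Proposition \ref{prop: Haagerup} is a form of Haagerup's criterion for weak expectations, which is based on Woronowicz's self-polar forms; see \cite{Woronowicz}, Chapters 22 and 23 of \cite{PisierBook}, and \cite{BMO}. Lemma \ref{lem: AO} is the Akemann-Ostrand property \cite{AO, Skandalis} in the form given in Chapter 15 of \cite{BO}. We include proofs of all three. Ozawa \cite{OzawaSolid} used the Akemann-Ostrand property to prove that relative commutants in $L(\Gamma)$ are injective, and weak amenability is combined with such arguments in the strong solidity theorems of Ozawa-Popa \cite{OzawaPopa} and Chifan-Sinclair \cite{ChifanSinclair}. Those results concern subalgebras of $L(\Gamma)$. The new point here is that the standard form of an \emph{arbitrary} representation can be compared with $\ell^2\Gamma$, and that disjointness from the regular representation moves this comparison to infinity in $\Gamma$.

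Section \ref{sec: prelim} fixes terminology. Section \ref{sec: tensors} develops a criterion for injectivity, which is applied to groups in Section \ref{sec: bidual}. Sections \ref{sec: extensions}, \ref{sec: tempered} and \ref{sec: duals} contain the applications to completely positive maps, unitary representations and duals, respectively.

\section{Preliminaries}\label{sec: prelim}

In this section, we collect the standard facts that we need. General references are \cite{BO, Pedersen, Takesaki}. All C*-algebras, inclusions of C*-algebras and representations are unital, and groups are countable and discrete. Inner products are linear in the first variable.

A von Neumann algebra $N\subseteq B(H)$ is \textbf{injective} if it is the range of a conditional expectation on $B(H)$. Injectivity passes to direct sums, direct summands and commutants. If the identity of $N$ factors through an injective von Neumann algebra by completely positive contractions, then $N$ is injective. We abbreviate ``unital completely positive'' to ucp.

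\begin{theorem}[\cite{Connes, EffrosLance, CE77}; see Chapter 9 of \cite{BO}]\label{thm: Connes}
A C*-algebra is nuclear if and only if its bidual is injective. A von Neumann algebra $N$ is injective if and only if its identity is a point-weak* limit of normal ucp maps of finite rank. In that case, the maps can be chosen to be composites of ucp maps through matrix algebras, with preadjoints converging pointwise in norm on $N_*$.
\end{theorem}

Each representation $\pi$ of a C*-algebra $A$ has a \textbf{central cover} $c(\pi)\in A^{**}$, a central projection such that $\pi$ induces an isomorphism $c(\pi)A^{**}\cong\pi(A)''$. Two representations are \textbf{disjoint} if their central covers are orthogonal, and \textbf{quasi-equivalent} if their central covers are equal. We call $\pi$ \textbf{injective} if $\pi(A)''$ is injective. The word will never mean ``one-to-one''.

By a \textbf{standard representation} of $A$, we mean a pair $(\pi,\xi)$, where $\xi$ is a unit vector which is cyclic and separating for $N=\pi(A)''$. If $A$ is separable, then its cyclic representations generate von Neumann algebras with separable preduals, and these have faithful normal states. Hence every central projection of $A^{**}$ is an orthogonal sum of central covers of standard representations.

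Let $J$ and $\Delta$ be the modular conjugation and modular operator of $(N,\xi)$. Then $J\xi=\xi$, $JNJ=N'$ and $J\Delta^{1/2}x\xi=x^*\xi$ for $x\in N$. The \textbf{self-polar form}
\begin{equation}\label{eqn: selfpolar}
s(x,y):=\ip{xJyJ\xi}{\xi}=\ip{\Delta^{1/4}x\xi}{\Delta^{1/4}y\xi}
\end{equation}
is an inner product on $N$. We will use the Heinz-Kato inequality \cite{Kato} in the following form. If a contraction $V$ preserves the domain of $\Delta^{1/2}$ and satisfies $\|\Delta^{1/2}V\eta\|\le\|\Delta^{1/2}\eta\|$ on it, then $\|\Delta^{1/4}V\eta\|\le\|\Delta^{1/4}\eta\|$ on it as well.

Now let $\Gamma$ be a group. Its regular representations on $\ell^2\Gamma$ are given by $\lambda_g\delta_x=\delta_{gx}$ and $\rho_g\delta_x=\delta_{xg^{-1}}$. We write $\Cr(\Gamma)$ and $L(\Gamma)$ for the C*-algebra and von Neumann algebra generated by $\lambda$, and $\tau$ for the canonical trace. A unitary representation of $\Gamma$ is \textbf{tempered} if it extends to $\Cr(\Gamma)$, and a tempered representation is \textbf{singular} if it is disjoint from $\lambda$. For $F\subseteq\Gamma$, we let $1_F$ denote the projection onto $\ell^2F$.

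If $\Lambda$ is a subgroup, then compression by $1_\Lambda$ defines a conditional expectation $E_\Lambda:\Cr(\Gamma)\to\Cr(\Lambda)$. For a state $\psi$ on $\Cr(\Lambda)$, the GNS representation of $\psi\circ E_\Lambda$ is the induced representation $\Ind_\Lambda^\Gamma\pi_\psi$. In particular, induction preserves temperedness.

\section{Positive definite tensors and injectivity}\label{sec: tensors}

In this section, we show how injectivity of one representation of a C*-algebra can be tested in a different representation. We write $\ol A$ for the conjugate C*-algebra of $A$, and $\odot$ for the algebraic tensor product.

\begin{definition}
A tensor $T\in A\odot\ol A$ is \textbf{positive definite} if it has the form $T=\sum_{i=1}^n x_i\otimes\ol{x_i}$. We let $\PD(A)$ denote the set of positive definite tensors. Given a standard representation $(\pi,\xi)$ of $A$, we define a $*$-representation $\sigma_\pi$ and a functional $\omega_\pi$ of $A\odot\ol A$ by
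\[ \sigma_\pi(x\otimes\ol y)=\pi(x)J\pi(y)J \quad\text{and}\quad \omega_\pi(T)=\ip{\sigma_\pi(T)\xi}{\xi}. \]
\end{definition}

The set $\PD(A)$ is a convex cone which contains $1$ and is closed under products and adjoints. For $T$ as above, $\omega_\pi(T)=\sum_i s(\pi(x_i),\pi(x_i))\ge0$. In particular, $\omega_\pi(T)=\omega_\pi(\re T)$, where $\re T=\frac12(T+T^*)\in\PD(A)$.

For the rest of this section, $M$ is a von Neumann algebra with a faithful normal tracial state, acting on $L^2(M)$, and $A\subseteq M$ is a weak* dense C*-subalgebra. We let $\sigma$ denote the representation $\sigma(x\otimes\ol y)\eta=x\eta y^*$ of $A\odot\ol A$ on $L^2(M)$.

\begin{definition}
The inclusion $A\subseteq M$ is \textbf{weakly amenable} if there is a net of normal finite rank maps $m_j:M\to M$, with ranges in $A$, such that $\sup_j\|m_j\|_{cb}<\infty$ and $\|m_j(x)-x\|\to0$ for all $x\in A$.
\end{definition}

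Under this hypothesis, the tracial representation dominates all others on positive definite tensors.

\begin{proposition}\label{prop: comparison}
Suppose that $A\subseteq M$ is weakly amenable, and let $(\pi,\xi)$ be any standard representation of $A$. Then $\omega_\pi(T)\le\|\sigma(T)\|$ for all $T\in\PD(A)$.
\end{proposition}

\begin{proof}
Let $C=\sup_j\|m_j\|_{cb}$. We first show that
\begin{equation}\label{eqn: constant}
\omega_\pi(T)\le C^2\|\sigma(T)\| \quad\text{whenever } T=T^*\in\PD(A).
\end{equation}
Write $T=\sum_{i=1}^n x_i\otimes\ol{x_i}$ and $S=\sigma(T)$. By rescaling, it suffices to assume that $\|S\|<1$ and prove that $\omega_\pi(T)\le C^2$. Since $S$ is self-adjoint,
\[ S\eta=\sum_i x_i\eta x_i^*=\sum_i x_i^*\eta x_i. \]
This operator preserves the cone $L^2(M)_+$ of positive square-integrable operators affiliated with $M$. Hence $h=\sum_{k\ge0}S^k(1)\in L^2(M)_+$ satisfies $h\ge1$ and $Sh\le h$.

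Let $q$ be the spectral projection of $h$ for an interval $[1,R]$, and set $b=qh$ and $y_i=qx_iq$. Then $b$ is bounded and invertible in $qMq$. Since $q(Sb)q\le q(Sh)q\le b$, we have
\[ \sum_i y_iby_i^*\le b \quad\text{and}\quad \sum_i y_i^*by_i\le b. \]
The functions $y_i(z)=b^{-z}y_ib^{z}\in qMq$ are entire and are bounded on the strip $|\re z|\le\frac12$. By the last two inequalities,
\[ \sum_i y_i(z)y_i(z)^*\le1 \ \text{ if } \re z=\tfrac12, \qquad \sum_i y_i(z)^*y_i(z)\le1 \ \text{ if } \re z=-\tfrac12. \]
Fix $j$, let $u=\pi\circ m_j$, and consider the vector-valued function
\[ f(z)=\big(\Delta^{1/4+z/2}\,u(y_i(z))\xi\big)_{i=1}^n. \]
The map $u$ has finite rank, and $u(M)\xi$ lies in the domain of $\Delta^{1/2}$. So $f$ is bounded and continuous on the strip and analytic in its interior. Moreover,
\begin{align*}
\|f(z)\|^2&=\sum_i\|u(y_i(z))\xi\|^2\le C^2 &&\text{if } \re z=-\tfrac12,\\
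\|f(z)\|^2&=\sum_i\|u(y_i(z))^*\xi\|^2\le C^2 &&\text{if } \re z=\tfrac12,
\end{align*}
because $\|u\|_{cb}\le C$. The three lines theorem and Equation (\ref{eqn: selfpolar}) give
\[ \sum_i s\big(u(qx_iq),u(qx_iq)\big)=\|f(0)\|^2\le C^2. \]
As $R\to\infty$, we have $u(qx_iq)\to u(x_i)$ in norm, since $m_j$ is normal and of finite rank. Taking this limit and then the limit over $j$, we obtain $\omega_\pi(T)\le C^2$. This proves (\ref{eqn: constant}).

To remove the constant, let $T\in\PD(A)$ and apply (\ref{eqn: constant}) to $(\re T)^{2k}$. By Jensen's inequality,
\[ \omega_\pi(T)^{2k}\le\omega_\pi\big((\re T)^{2k}\big)\le C^2\|\sigma(T)\|^{2k}. \]
Now take $2k$-th roots and let $k\to\infty$.
\end{proof}

Next, we turn an inequality for positive definite tensors into an extension of $\pi$. The argument is Haagerup's.

\begin{proposition}\label{prop: Haagerup}
Let $A\subseteq D$ be an inclusion of C*-algebras, and let $(\pi,\xi)$ be a standard representation of $A$. Suppose that $\omega_\pi(T)\le\|T\|_{\min}$ for all $T\in\PD(A)$. Then $\pi$ extends to a ucp map $E:D\to\pi(A)''$.
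\end{proposition}

\begin{proof}
Let $N=\pi(A)''$, and let $K$ be the state space of $D\otimes_{\min}\ol D$. For $T\in\PD(A)$, define a continuous affine function on $K$ by $g_T(\Omega)=\re\Omega(T)-\omega_\pi(T)$. With $c=\|T\|_{\min}$, the hypothesis gives
\[ c+\omega_\pi(T)=\omega_\pi(c+\re T)\le\|c+\re T\|_{\min}=c+\max_{\Omega\in K}\re\Omega(T). \]
So $\max g_T\ge0$ for each $T$.

We claim that a single $\Omega\in K$ satisfies $g_T(\Omega)\ge0$ for all $T\in\PD(A)$. Otherwise, by compactness, there are $T_1,\dots,T_k$ such that the compact convex set $\{(g_{T_l}(\Omega))_l:\Omega\in K\}$ misses $[0,\infty)^k$. Separating these sets, we find $c_l\ge0$ such that $g_T<0$ on $K$ for $T=\sum_l c_lT_l$. This is a contradiction.

The formula $\kappa(x\otimes\ol y)=y\otimes\ol x$ defines a conjugate linear $*$-automorphism of $D\otimes_{\min}\ol D$ which fixes $\PD(A)$ pointwise. Replacing $\Omega$ by $\frac12(\Omega+\ol{\Omega\circ\kappa})$, we may assume that $\Omega$ is real on $\PD(A)$. Then
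\[ (x,y)\mapsto\Omega(x\otimes\ol y)-s(\pi(x),\pi(y)) \]
is a positive semidefinite form on $A$ which vanishes at $(1,1)$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eqn: marginals}
\Omega(x\otimes\ol1)=\ip{\pi(x)\xi}{\xi} \quad\text{and}\quad \Omega(1\otimes\ol y)=\ip{J\pi(y)J\xi}{\xi} \qquad (x,y\in A).
\end{equation}

For $d\in D_+$, the positive functional $\ol y\mapsto\Omega(d\otimes\ol y)$ on $\ol A$ is dominated by $\|d\|$ times the second functional in (\ref{eqn: marginals}). The vector $\xi$ is cyclic for $J\pi(A)J$, and the commutant of this algebra is $N$. Hence there is a unique unital positive linear map $E:D\to N$ with
\[ \Omega(d\otimes\ol y)=\ip{E(d)J\pi(y)J\xi}{\xi}=s(E(d),\pi(y)) \qquad (d\in D,\ y\in A). \]
It is completely positive, since for $w=\sum_l d_l\otimes\ol{y_l}$ we have
\[ \sum_{k,l}\ip{E(d_k^*d_l)J\pi(y_l)J\xi}{J\pi(y_k)J\xi}=\Omega(w^*w)\ge0. \]

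It remains to check that $E(x)=\pi(x)$ for $x\in A$. By (\ref{eqn: marginals}), $\ip{E(x)\xi}{\xi}=\ip{\pi(x)\xi}{\xi}$ on $A$. The Schwarz inequality for $E$ then gives
\[ \|E(x)\xi\|\le\|\pi(x)\xi\| \quad\text{and}\quad \|E(x)^*\xi\|\le\|\pi(x)^*\xi\|. \]
So $V\pi(x)\xi=E(x)\xi$ defines a contraction satisfying $\|\Delta^{1/2}V\eta\|\le\|\Delta^{1/2}\eta\|$ for $\eta\in\pi(A)\xi$. This subspace is a core for $\Delta^{1/2}$, by Kaplansky's density theorem. The Heinz-Kato inequality therefore shows that $s(E(x),E(x))\le s(\pi(x),\pi(x))$. On the other hand,
\[ s(E(x),\pi(x))=\Omega(x\otimes\ol x)\ge s(\pi(x),\pi(x)). \]
Together these inequalities give $s(E(x)-\pi(x),E(x)-\pi(x))\le0$. We conclude that $E(x)=\pi(x)$.
\end{proof}

\begin{lemma}\label{lem: nuclear}
Let $A\subseteq D$ with $D$ nuclear. If a representation $\pi$ of $A$ extends to a ucp map $E:D\to\pi(A)''$, then $\pi$ is injective.
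\end{lemma}

\begin{proof}
Identify $\pi(A)''$ with $c(\pi)A^{**}\subseteq A^{**}\subseteq D^{**}$. The normal extension of $E$ to $D^{**}$ restricts on $A^{**}$ to the normal extension of $\pi$, which is multiplication by $c(\pi)$. Thus the identity of $\pi(A)''$ factors by completely positive contractions through $D^{**}$, and $D^{**}$ is injective by Theorem \ref{thm: Connes}.
\end{proof}

The norm $\|\sigma(T)\|$ in Proposition \ref{prop: comparison} is usually larger than the norm $\|T\|_{\min}$ in Proposition \ref{prop: Haagerup}. The next theorem allows us to discard any part of $L^2(M)$ which can be cut away without affecting $\pi$.

\begin{theorem}\label{thm: criterion}
Suppose that $A\subseteq M$ is weakly amenable and that $A$ is contained in a nuclear C*-algebra. Let $(\pi,\xi)$ be a standard representation of $A$. Assume that for every $T\in\PD(A)$ and $\varepsilon>0$ there is a positive contraction $a\in A$ with
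\[ \ip{\pi(a)\xi}{\xi}\ge1-\varepsilon \quad\text{and}\quad \|\sigma(T)\,a\|_{B(L^2(M))}\le\|T\|_{\min}+\varepsilon. \]
Then $\pi$ is injective.
\end{theorem}

\begin{proof}
Given $T$ and $\varepsilon$, choose $a$ as in the statement. The tensor $T_a=(a\otimes\ol a)T(a\otimes\ol a)$ is positive definite, and $\sigma(a\otimes\ol a)$ is the product of the left and right multiplications by $a$. By Proposition \ref{prop: comparison},
\[ \omega_\pi(T_a)\le\|\sigma(T_a)\|\le\|\sigma(T)a\|\le\|T\|_{\min}+\varepsilon. \]
Now $\omega_\pi(T_a)=\ip{\sigma_\pi(T)\eta}{\eta}$, where $\eta=\pi(a)J\pi(a)\xi$. Since $(1-a)^2\le1-a$, we have $\|\pi(a)\xi-\xi\|\le\sqrt\varepsilon$, and hence $\|\eta-\xi\|\le2\sqrt\varepsilon$. Letting $\varepsilon\to0$ gives $\omega_\pi(T)\le\|T\|_{\min}$. The result follows from Proposition \ref{prop: Haagerup} and Lemma \ref{lem: nuclear}.
\end{proof}

We record a first consequence, which does not refer to groups.

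\begin{corollary}\label{cor: abstract}
Suppose that $A\subseteq M$ is weakly amenable, and that $A$ is separable and contained in a nuclear C*-algebra. Assume that the essential norm of $\sigma(T)$ is at most $\|T\|_{\min}$ for every $T\in\PD(A)$. Then $A^{**}=M\oplus N$ with $N$ injective.
\end{corollary}

\begin{proof}
Let $z$ be the central cover of the representation of $A$ on $L^2(M)$. It suffices to prove that each standard representation $(\pi,\xi)$ with $c(\pi)\le1-z$ is injective. By Kaplansky's density theorem, there is a net of positive contractions $a_j\in A$ converging strongly to $1-z$ in $A^{**}$. Then $\ip{\pi(a_j)\xi}{\xi}\to1$, while $a_j\to0$ strongly on $L^2(M)$. Given $T$ and $\varepsilon$, choose a finite rank projection $p$ with $\|\sigma(T)(1-p)\|<\|T\|_{\min}+\varepsilon$. Since $\|pa_j\|=\|a_jp\|\to0$, the element $a_j$ satisfies the conditions of Theorem \ref{thm: criterion} for large $j$.
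\end{proof}

\section{The bidual of a reduced group C*-algebra}\label{sec: bidual}

In this section, we prove the main theorem. From now on $A=\Cr(\Gamma)$ and $M=L(\Gamma)$, so that $L^2(M)=\ell^2\Gamma$ and $\sigma(\lambda_g\otimes\ol{\lambda_h})=\lambda_g\rho_h$. We begin with the hypotheses on $\Gamma$; see Sections 12.3 and 15.1 of \cite{BO}.

\begin{definition}
Let $\Gamma$ be a group, and let $\G$ be a nonempty family of subgroups.
\begin{enumerate}
\item We call $\Gamma$ \textbf{weakly amenable} with constant $C$ if there are finitely supported functions $f_j$ on $\Gamma$, converging pointwise to $1$, such that the normal maps $m_j:\lambda_g\mapsto f_j(g)\lambda_g$ on $L(\Gamma)$ satisfy $\|m_j\|_{cb}\le C$.
\item A subset of $\Gamma$ is \textbf{small} relative to $\G$ if it is contained in a finite union of sets $g\Lambda h$ with $g,h\in\Gamma$ and $\Lambda\in\G$.
\item We call $\Gamma$ \textbf{bi-exact relative to $\G$} if it is exact and there is a map $x\mapsto\mu_x$ from $\Gamma$ to the probability measures on $\Gamma$ such that
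\[ \{x\in\Gamma:\|\mu_{gxh}-g\mu_x\|_1\ge\varepsilon\} \]
is small for all $g,h\in\Gamma$ and $\varepsilon>0$. When $\G$ consists of the trivial subgroup, we call $\Gamma$ \textbf{bi-exact}.
\end{enumerate}
\end{definition}

If $\Gamma$ is weakly amenable, then the maps $m_j$ show that the inclusion $A\subseteq M$ is weakly amenable. If $\Gamma$ is exact, then $A$ is contained in the nuclear C*-algebra $\ell^\infty(\Gamma)\rtimes_r\Gamma$ (Section 5.1 of \cite{BO}).

\begin{example}\label{ex: groups}
Hyperbolic groups are weakly amenable \cite{OzawaWA} and bi-exact (Section 5.3 and Chapter 15 of \cite{BO}). So are the discrete subgroups of connected simple Lie groups of real rank one with finite center \cite{CowlingHaagerup, Skandalis, BO}.

A product $\Gamma_1\times\dots\times\Gamma_n$ of weakly amenable bi-exact groups is weakly amenable, and it is bi-exact relative to the subgroups $\prod_{j\ne i}\Gamma_j$, $1\le i\le n$. To see this, take products of the functions and of the measures in the definition.
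\end{example}

\begin{lemma}\label{lem: AO}
Let $\Gamma$ be bi-exact relative to $\G$. For every $T\in A\odot\ol A$ and $\varepsilon>0$, there is a small set $F$ such that $\|\sigma(T)1_{\Gamma\setminus F}\|\le\|T\|_{\min}+\varepsilon$.
\end{lemma}

\begin{proof}
By approximation, we may assume that $T=\sum c_{g,h}\lambda_g\otimes\ol{\lambda_h}$ is a finite sum. Define $W:\ell^2\Gamma\to\ell^2\Gamma\otimes\ell^2\Gamma$ by
\[ W\delta_x=\sum_{y\in\Gamma}\mu_x(y)^{1/2}\,\delta_y\otimes\delta_{y^{-1}x}. \]
This is an isometry, since $W\delta_x$ is a unit vector supported on the pairs with product $x$. Let $R_{g,h}=(\lambda_g\otimes\rho_h)W-W\lambda_g\rho_h$. The vector $R_{g,h}\delta_x$ is supported on the pairs with product $gxh^{-1}$, so these vectors are orthogonal for distinct $x$. Moreover,
\[ \|R_{g,h}\delta_x\|^2=\|(g\mu_x)^{1/2}-\mu_{gxh^{-1}}^{1/2}\|_2^2\le\|g\mu_x-\mu_{gxh^{-1}}\|_1. \]
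Hence there is a small set $F$ with $\sum|c_{g,h}|\,\|R_{g,h}1_{\Gamma\setminus F}\|\le\varepsilon$. It follows that
\[ \|\sigma(T)1_{\Gamma\setminus F}\|=\|W\sigma(T)1_{\Gamma\setminus F}\|\le\Big\|\sum c_{g,h}\lambda_g\otimes\rho_h\Big\|+\varepsilon=\|T\|_{\min}+\varepsilon. \qedhere \]
\end{proof}

\begin{definition}
We let $z_\G\in A^{**}$ denote the supremum of the central covers of the representations $\Ind_\Lambda^\Gamma\theta$, where $\Lambda\in\G$ and $\theta$ is a tempered representation of $\Lambda$.
\end{definition}

The next lemma shows that small sets can be cut away without affecting a representation which lies under $1-z_\G$.

\begin{lemma}\label{lem: cutoff}
Let $(\pi,\xi)$ be a standard representation of $A$ with $c(\pi)\le1-z_\G$. For every small set $F$ and $\varepsilon>0$, there is a positive contraction $a\in A$ with $\ip{\pi(a)\xi}{\xi}\ge1-\varepsilon$ and $\|1_Fa\|\le\varepsilon$.
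\end{lemma}

\begin{proof}
Suppose that $F\subseteq\bigcup_{l=1}^k g_l\Lambda_lh_l$ with $\Lambda_l\in\G$. Let
\[ p_l=1_{g_l\Lambda_lh_l}=\lambda_{g_l}\rho_{h_l}^*1_{\Lambda_l}\rho_{h_l}\lambda_{g_l}^*, \]
and define $\Phi_l:A\to\Cr(\Lambda_l)$ by $\Phi_l(a)=E_{\Lambda_l}(\lambda_{g_l}^*a\lambda_{g_l})$. Since $A$ commutes with $\rho$, we have $\|p_lap_l\|=\|\Phi_l(a)\|$. So every positive contraction $a\in A$ satisfies
\begin{equation}\label{eqn: cutoff}
\|1_Fa\|^2\le\sum_l\|ap_la\|=\sum_l\|p_la^2p_l\|\le\sum_l\|\Phi_l(a)\|.
\end{equation}

Choose a net of positive contractions $a_j\in A$ converging weak* to $1-z_\G$. Passing to a tail, we may assume that $\ip{\pi(a_j)\xi}{\xi}\ge1-\varepsilon$ for all $j$. If $\psi$ is a state on $\Cr(\Lambda_l)$, then $\psi\circ\Phi_l$ is a vector state of $\Ind_{\Lambda_l}^\Gamma\pi_\psi$, and therefore $\psi(\Phi_l(a_j))\to0$. Thus $(\Phi_l(a_j))_l$ tends weakly to zero in the Banach space $\bigoplus_l\Cr(\Lambda_l)$. By Mazur's theorem, some convex combination $a$ of the $a_j$ satisfies $\sum_l\|\Phi_l(a)\|\le\varepsilon^2$. By (\ref{eqn: cutoff}), this element has the required properties.
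\end{proof}

\begin{theorem}\label{thm: main}
Let $\Gamma$ be weakly amenable and bi-exact relative to $\G$. Then the von Neumann algebra $(1-z_\G)\Cr(\Gamma)^{**}$ is injective. In other words, a tempered representation of $\Gamma$ is injective whenever it is disjoint from all representations induced from tempered representations of members of $\G$.
\end{theorem}

\begin{proof}
It suffices to prove that each standard representation $(\pi,\xi)$ with $c(\pi)\le1-z_\G$ is injective. Let $T\in\PD(A)$ and $\varepsilon>0$. Choose $F$ by Lemma \ref{lem: AO}, and then choose $a$ by Lemma \ref{lem: cutoff}. We have $\ip{\pi(a)\xi}{\xi}\ge1-\varepsilon$ and
\[ \|\sigma(T)a\|\le\|\sigma(T)1_{\Gamma\setminus F}\|+\|\sigma(T)\|\,\|1_Fa\|\le\|T\|_{\min}+(1+\|\sigma(T)\|)\varepsilon. \]
Since $\varepsilon$ is arbitrary, Theorem \ref{thm: criterion} applies.
\end{proof}

A representation induced from the trivial subgroup is a multiple of $\lambda$. So when $\G$ consists of the trivial subgroup, $z_\G=c(\lambda)$, and we obtain Theorem \ref{thm: A}.

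\begin{example}
Neither hypothesis of Theorem \ref{thm: A} can be omitted. Suppose that $\Gamma$ has an infinite amenable normal subgroup $\Lambda$ with non-amenable quotient. The representation on $\ell^2(\Gamma/\Lambda)$ is tempered, and it is singular because $\Lambda$ acts trivially. It generates the non-injective algebra $L(\Gamma/\Lambda)$. This applies to $\Z\times\F_2$, which is weakly amenable, and to $\Z^2\rtimes SL_2(\Z)$, which is bi-exact \cite{OzawaExample}.
\end{example}

\section{Extensions of completely positive maps}\label{sec: extensions}

We now return to the extension problem. Throughout this section, $\Gamma$ is weakly amenable and bi-exact, $z=c(\lambda)$ and $N=(1-z)A^{**}$.

We allow non-unital domains, in the setting of Section 3 of \cite{Russell}. By the representation theorem proved there, a \textbf{matrix gauge $*$-vector space} may be taken to be a self-adjoint subspace of some $B(H)$, with the gauges $\nu_n(x)=\|x_+\|$ on its self-adjoint matrices. A self-adjoint linear map is \textbf{completely gauge contractive} if it does not increase any $\nu_n$. On operator systems, these maps are exactly the completely positive contractions. Russell's extension theorem states that a completely gauge contractive map into $B(H)$ has a completely gauge contractive extension to any larger matrix gauge $*$-vector space.

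\begin{definition}
Let $P$ be a von Neumann algebra. A completely positive map $\theta:A\to P$ is \textbf{absolutely continuous} if it extends to a normal map on $L(\Gamma)$. It is \textbf{singular} if its normal extension $\widetilde\theta:A^{**}\to P$ satisfies $\widetilde\theta(z)=0$.
\end{definition}

The following result contains Theorem \ref{thm: B}.

\begin{theorem}\label{thm: extension}
Let $P$ be a von Neumann algebra, and let $\theta:A\to P$ be a completely positive contraction. Then
\begin{enumerate}
\item There is a unique decomposition $\theta=\theta_a+\theta_s$ into an absolutely continuous and a singular completely positive map.
\item For every matrix gauge $*$-vector space $\mathcal{W}$ containing $A$ with its usual gauge, $\theta_s$ has a completely gauge contractive extension $\mathcal{W}\to P$.
\item The map $\theta_s$ is a point-weak* limit of composites of completely positive contractions through matrix algebras.
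\end{enumerate}
\end{theorem}

\begin{proof}
Set $\theta_a(x)=\widetilde\theta(zx)$ and $\theta_s(x)=\widetilde\theta((1-z)x)$. This is a decomposition as in (1). It is unique because the normal extension to $A^{**}$ of an absolutely continuous map vanishes on $N$, while that of a singular map vanishes on $zA^{**}$.

We have $\theta_s=\widetilde\theta\circ\pi_s$, where $\pi_s:A\to N$ is multiplication by $1-z$. Represent $N$ faithfully and normally on a Hilbert space $H$. By Theorem \ref{thm: A}, there is a conditional expectation $E:B(H)\to N$. If $\Phi:\mathcal{W}\to B(H)$ is a completely gauge contractive extension of $\pi_s$, then $\widetilde\theta\circ E\circ\Phi$ is the extension required in (2). For (3), insert the approximating maps of Theorem \ref{thm: Connes} for $N$ between $\pi_s$ and $\widetilde\theta$.
\end{proof}

For representations, singularity is also necessary.

\begin{corollary}\label{cor: equivalence}
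Suppose in addition that $\Gamma$ is not amenable, and let $D$ be a nuclear C*-algebra containing $A$. For a tempered representation $\pi$, the following are equivalent.
\begin{enumerate}
\item $\pi$ is singular.
\item $\pi$ is injective.
\item $\pi$ extends to a ucp map $D\to\pi(A)''$.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement (1) implies (2) by Theorem \ref{thm: A}. Statements (2) and (3) are equivalent by Arveson's theorem and Lemma \ref{lem: nuclear}. Suppose that (2) holds and (1) fails. Then $L(\Gamma)$ has a nonzero injective summand $Q$, and the homomorphism $A\to Q$ extends to a ucp map $\Phi:B(\ell^2\Gamma)\to Q$. The unitaries $\lambda_g$ lie in the multiplicative domain of $\Phi$. So composing $\Phi$ with a tracial state of $Q$ gives an invariant mean on $\ell^\infty(\Gamma)$, a contradiction.
\end{proof}

\begin{example}
Let $\Gamma$ be a non-elementary hyperbolic group with Gromov boundary $\partial\Gamma$, and take $D=C(\partial\Gamma)\rtimes_r\Gamma$, which is nuclear (Section 5.3 of \cite{BO}). By Corollary \ref{cor: equivalence}, every singular representation $\pi$ admits a $\Gamma$-equivariant ucp map from $C(\partial\Gamma)$ into $\pi(\Gamma)''$ itself.
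\end{example}

\section{Tempered representations}\label{sec: tempered}

In this section, we give three consequences for unitary representations. The first reduces the tempered factor representations of a product of hyperbolic groups to the injective ones. Recall that $L(\Gamma)$ is a factor exactly when $\Gamma$ is \textbf{icc}, meaning that its nontrivial conjugacy classes are infinite.

\begin{corollary}
Let $\Gamma_1,\dots,\Gamma_n$ be icc hyperbolic groups. Every tempered factor representation of $\Gamma_1\times\dots\times\Gamma_n$ is quasi-equivalent to $\lambda_S\otimes\theta$ for some $S\subseteq\{1,\dots,n\}$, where $\lambda_S$ is the regular representation of $\prod_{i\in S}\Gamma_i$ and $\theta$ is an injective tempered factor representation of $\prod_{i\notin S}\Gamma_i$.
\end{corollary}

\begin{proof}
Let $\pi$ be a tempered factor representation. If it is injective, take $S=\emptyset$. Otherwise, apply Theorem \ref{thm: main} to the family in Example \ref{ex: groups}. The minimal central projection $c(\pi)$ then lies under $c(\lambda_{\Gamma_i}\otimes\theta)$ for some $i$ and some tempered representation $\theta$ of $\Lambda=\prod_{j\ne i}\Gamma_j$. The center of $L(\Gamma_i)\vt\theta(\Lambda)''$ is that of $\theta(\Lambda)''$. So $\pi$ is quasi-equivalent to $\lambda_{\Gamma_i}\otimes\theta_0$ for a factor subrepresentation $\theta_0$ of $\theta$. The result follows by induction on $n$.
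\end{proof}

The second consequence concerns Hilbert bimodules over von Neumann algebras. The \textbf{coarse} $L(\Gamma)$-$L(\Lambda)$-bimodule is $\ell^2\Gamma\otimes\ell^2\Lambda$.

\begin{corollary}
Let $\Gamma$ and $\Lambda$ be hyperbolic groups, and let $H$ be an $L(\Gamma)$-$L(\Lambda)$-bimodule which is weakly contained in the coarse bimodule. Then $H=H_0\oplus H_1$, where $H_0$ is contained in a multiple of the coarse bimodule and the algebra of bimodule endomorphisms of $H_1$ is injective.
\end{corollary}

\begin{proof}
Let $H_0$ be the largest sub-bimodule contained in a multiple of the coarse bimodule. Its complement $H_1$ carries a singular representation $\pi$ of $\Gamma\times\Lambda$. Write a tempered representation of $\Lambda$ as $\theta_a\oplus\theta_s$, where $\theta_a$ is contained in a multiple of $\lambda_\Lambda$ and $\theta_s$ is singular. Then $\pi$ is disjoint from $\lambda_\Gamma\otimes\theta_a$ because $\pi$ is singular. It is disjoint from $\lambda_\Gamma\otimes\theta_s$ because its restriction to $\Lambda$ extends normally to $L(\Lambda)$. Thus $\pi$ is disjoint from every representation induced from a tempered representation of $\Lambda$, and similarly for $\Gamma$. By Theorem \ref{thm: main}, $\pi(\Gamma\times\Lambda)''$ is injective, and hence so is its commutant.
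\end{proof}

\begin{corollary}
Let $\Lambda$ be a normal subgroup of a hyperbolic group $\Gamma$. Suppose that $\Gamma$ has a unitary representation $\pi$ on an infinite-dimensional space $H$ whose restriction to $\Lambda$ is tempered and irreducible. Then $\Gamma/\Lambda$ is amenable.
\end{corollary}

\begin{proof}
The representation $\pi\otimes\lambda_{\Gamma/\Lambda}\cong\Ind_\Lambda^\Gamma(\pi|_\Lambda)$ is tempered. The von Neumann algebra it generates contains $\pi(\Lambda)''\otimes1=B(H)\otimes1$, and so equals $B(H)\vt L(\Gamma/\Lambda)$. This algebra is properly infinite, whereas $L(\Gamma)$ is finite, so the representation is singular. By Theorem \ref{thm: A}, $L(\Gamma/\Lambda)$ is injective. Therefore $\Gamma/\Lambda$ is amenable.
\end{proof}

\section{Duals of reduced group C*-algebras}\label{sec: duals}

We conclude by proving Theorem \ref{thm: C}. As in Section 7 of \cite{Russell}, we regard elements of $M_k(A^*)$ as maps from $A$ to $M_k$. The dual $A^*$ is then a noncommutative base space, whose \textbf{matrix base} consists of the sets
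\[ B_k=\{f\in M_k(A^*): f \text{ is ucp}\}. \]
The predual of a von Neumann algebra is treated in the same way, using normal ucp maps. An \textbf{isomorphism} of such spaces is a linear bijection which carries each $B_k$ onto $B_k$. Completely bounded norms refer to the usual dual operator space structure.

The following lemma is a routine consequence of Glimm's theorem and the structure of injective von Neumann algebras. For a C*-algebra $B$, let $I(B)$ be the largest direct summand of $B^{**}$ which is injective and properly infinite.

\begin{lemma}\label{lem: Glimm}
The algebras $I(B)$, for $B$ separable and not of type I, are all isomorphic.
\end{lemma}

\begin{proof}
Write $P\preceq Q$ if $P$ is isomorphic to a direct summand of $Q$. The Schr\"oder-Bernstein argument, applied to central projections, shows that $P\preceq Q\preceq P$ implies $P\cong Q$. Let $(P_i)$ be a family of cardinality $2^{\aleph_0}$ which lists each isomorphism class of properly infinite injective von Neumann algebras with separable predual $2^{\aleph_0}$ times, and let $U=\prod_i P_i$. We show that $I(B)\cong U$. Since $B$ has at most $2^{\aleph_0}$ states, $I(B)\preceq U$.

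Let $\mathfrak{A}$ be the CAR algebra. Each $P_i$ is approximately finite dimensional (\cite{Connes}; see Chapter XVI of \cite{Takesaki}). Hence $P_i\cong\theta_i(\mathfrak{A})''$ for some representation $\theta_i$, by \cite{ElliottWoods}. Choose pairwise inequivalent irreducible representations $\kappa_i$ of $\mathfrak{A}$. The representations $\theta_i\otimes\kappa_i$ of $\mathfrak{A}\otimes\mathfrak{A}\cong\mathfrak{A}$ are pairwise disjoint and generate $P_i\vt B(\ell^2)\cong P_i$. Thus $U\preceq\mathfrak{A}^{**}$.

By Glimm's theorem (Theorem 6.7.3 of \cite{Pedersen}), there is a closed projection $q\in B^{**}$ such that $qBq$ is a C*-algebra isomorphic to $\mathfrak{A}$. Because $q$ is closed, each state of $qBq$ extends normally to $qB^{**}q$, so $qB^{**}q\cong\mathfrak{A}^{**}$. We therefore obtain orthogonal central projections $e_i\in B^{**}$ such that $qe_i$ has central support $e_i$ and $qe_iB^{**}q\cong P_i$. Each $e_i$ is the central cover of a cyclic representation, so $e_iB^{**}$ has separable predual. The properly infinite projection $qe_i$ is consequently equivalent to $e_i$. It follows that $e_iB^{**}\cong P_i$, and $U\preceq I(B)$.
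\end{proof}

\begin{theorem}\label{thm: dual}
Let $\Gamma$ be an infinite weakly amenable bi-exact group such that $\tau$ is the only tracial state of $\Cr(\Gamma)$. Then
\[ \Cr(\Gamma)^{**}\cong L(\Gamma)\oplus\mathcal{O}_2^{**}, \]
and hence $\Cr(\Gamma)^*\cong L(\Gamma)_*\oplus_1\mathcal{O}_2^*$ as noncommutative base spaces. For two such groups, the duals are isomorphic if and only if the group von Neumann algebras are isomorphic.
\end{theorem}

\begin{proof}
Write $A^{**}=L(\Gamma)\oplus N$ as in Theorem \ref{thm: A}. By uniqueness of the trace, $L(\Gamma)$ is a $\mathrm{II}_1$ factor and $N$ has no finite summand. So $A$ is not of type I, and $N=I(A)$. The algebra $\mathcal{O}_2$ is nuclear, has no tracial state and is not of type I. Hence $N\cong I(\mathcal{O}_2)=\mathcal{O}_2^{**}$ by Lemma \ref{lem: Glimm}.

For the last statement, the adjoint of an isomorphism of the duals is a unital complete order isomorphism of the biduals. Such a map is a $*$-isomorphism, and so it preserves the finite summand. The converse follows from the first statement.
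\end{proof}

The uniqueness hypothesis holds for non-abelian free groups by Powers' theorem \cite{Powers}. We now turn to approximation properties.

\begin{theorem}\label{thm: AP}
Let $\Gamma$ be bi-exact and weakly amenable with constant $C$. Then the identity of $\Cr(\Gamma)^*$ is a point-norm limit of finite rank maps whose completely bounded norms are at most $C$.
\end{theorem}

\begin{proof}
The preadjoints of the maps $m_j$ converge pointwise to the identity of $L(\Gamma)_*$, since they are uniformly bounded and converge on the dense span of the functionals $\tau(\lambda_g\,\cdot\,)$. By Theorems \ref{thm: A} and \ref{thm: Connes}, there are normal ucp finite rank maps $\Psi_i$ on $N$ whose preadjoints converge pointwise to the identity of $N_*$. The preadjoints of the maps $m_j\oplus\Psi_i$ have the required properties.
\end{proof}

Free groups are weakly amenable with constant $1$ (Section 12.3 of \cite{BO}). So Theorems \ref{thm: dual} and \ref{thm: AP} together prove Theorem \ref{thm: C}. Our final result determines how much of the matrix order the approximations can respect.

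\begin{theorem}
Let $A=\Cr(\F_n)$ with $2\le n<\infty$.
\begin{enumerate}
\item For each $k\in\mathbb{N}$, the identity of $A^*$ is a point-norm limit of finite rank maps which carry $B_k$ into $B_k$ and whose completely bounded norms tend to $1$.
\item It is not a point-norm limit of finite rank maps which carry $B_k$ into $B_k$ for all $k$ simultaneously.
\end{enumerate}
\end{theorem}

\begin{proof}
The adjoints of maps as in (2) would be normal ucp finite rank maps converging to the identity of $A^{**}$. By Theorem \ref{thm: Connes}, $L(\F_n)$ would then be injective, which it is not. This proves (2).

For (1), let $\Pi_l$ be the multiplier on $L(\F_n)$ given by the indicator function of the words of length $l$. Haagerup \cite{Haagerup} proved that $\lambda_g\mapsto r^{|g|}\lambda_g$ defines a normal ucp map $m_r$ for $0<r<1$, and that $\|\Pi_lx\|\le(l+1)\|\Pi_lx\|_2$. Since $\|\Pi_lx\|_2^2=\tau(x(\Pi_lx)^*)\le\|x\|_1\|\Pi_lx\|$, it follows that
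\[ \|\Pi_lx\|\le(l+1)^2\|x\|_1. \]
Also $\|\Pi_l\|_{cb}=O(l+1)$, by \cite{OzawaWA}. Set
\[ R=\sum_{l>L}r^l\Pi_l, \qquad \delta=\sum_{l>L}r^l(l+1)^2, \qquad \Phi=\frac{m_r-R+k\delta\,\tau(\cdot)1}{1+k\delta}. \]
The map $\Phi$ is normal, unital and of finite rank, and $\|\Phi\|_{cb}\le1+\|R\|_{cb}$.

We claim that $\Phi$ is $k$-positive. Let $x=(x_{ij})\in M_k(L(\F_n))$ be positive. After adding a small multiple of the identity and conjugating by an invertible scalar matrix, we may assume that $(\tau(x_{ij}))=I_k$. The Cauchy-Schwarz inequality then gives $\|x_{ij}\|_1\le1$, so $\|R(x_{ij})\|\le\delta$. The self-adjoint matrix $(R(x_{ij}))$ is therefore at most $k\delta I_k\otimes1$, and the claim follows.

Let $r\to1$, and choose $L=L(r)$ so that $\delta\to0$ and $\|R\|_{cb}\to0$. As in the proof of Theorem \ref{thm: AP}, the preadjoints of the maps $\Phi\oplus\Psi_i$ converge pointwise to the identity of $A^*$. They carry $B_k$ into $B_k$, because every unital $k$-positive map into $M_k$ is completely positive.
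\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} C.~A. Akemann and P.~A. Ostrand.
On a tensor product C*-algebra associated with the free group on two generators.
\emph{J. Math. Soc. Japan}, 27:589--599, 1975.

\bibitem{Arveson} W.~B. Arveson.
Subalgebras of C*-algebras.
\emph{Acta Math.}, 123:141--224, 1969.

\bibitem{BaderMuchnik} U.~Bader and R.~Muchnik.
Boundary unitary representations: irreducibility and rigidity.
\emph{J. Mod. Dyn.}, 5:49--69, 2011.

\bibitem{BMO} J.~Bannon, A.~Marrakchi, and N.~Ozawa.
Full factors and co-amenable inclusions.
\emph{Comm. Math. Phys.}, 378:1107--1121, 2020.

\bibitem{BlecherHay} D.~P. Blecher and D.~M. Hay.
Base norm spaces--classical, complex, and noncommutative.
\emph{arXiv:2602.03446}, 2026.

\bibitem{BO} N.~P. Brown and N.~Ozawa.
\emph{C*-algebras and finite-dimensional approximations}.
Graduate Studies in Mathematics 88. American Mathematical Society, 2008.

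\bibitem{ChifanSinclair} I.~Chifan and T.~Sinclair.
On the structural theory of $\mathrm{II}_1$ factors of negatively curved groups.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 46:1--33, 2013.

\bibitem{CE77} M.-D. Choi and E.~G. Effros.
Nuclear C*-algebras and injectivity: the general case.
\emph{Indiana Univ. Math. J.}, 26:443--446, 1977.

\bibitem{CE78} M.-D. Choi and E.~G. Effros.
Nuclear C*-algebras and the approximation property.
\emph{Amer. J. Math.}, 100:61--79, 1978.

\bibitem{Connes} A.~Connes.
Classification of injective factors.
\emph{Ann. of Math.}, 104:73--115, 1976.

\bibitem{CowlingHaagerup} M.~Cowling and U.~Haagerup.
Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one.
\emph{Invent. Math.}, 96:507--549, 1989.

\bibitem{CowlingSteger} M.~Cowling and T.~Steger.
The irreducibility of restrictions of unitary representations to lattices.
\emph{J. Reine Angew. Math.}, 420:85--98, 1991.

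\bibitem{EffrosLance} E.~G. Effros and E.~C. Lance.
Tensor products of operator algebras.
\emph{Adv. Math.}, 25:1--34, 1977.

\bibitem{ElliottWoods} G.~A. Elliott and E.~J. Woods.
The equivalence of various definitions for a properly infinite von Neumann algebra to be approximately finite dimensional.
\emph{Proc. Amer. Math. Soc.}, 60:175--178, 1976.

\bibitem{Glimm} J.~Glimm.
Type I C*-algebras.
\emph{Ann. of Math.}, 73:572--612, 1961.

\bibitem{Haagerup} U.~Haagerup.
An example of a non nuclear C*-algebra, which has the metric approximation property.
\emph{Invent. Math.}, 50:279--293, 1979.

\bibitem{HKM} A.~Humeniuk, M.~Kennedy, and N.~Manor.
An extension property for noncommutative convex sets and duality for operator systems.
\emph{arXiv:2312.04791}, 2023.

\bibitem{Kato} T.~Kato.
A generalization of the Heinz inequality.
\emph{Proc. Japan Acad.}, 37:305--308, 1961.

\bibitem{Ng} C.-K. Ng.
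Dual spaces of operator systems.
\emph{J. Math. Anal. Appl.}, 508, 2022.

\bibitem{OzawaSolid} N.~Ozawa.
Solid von Neumann algebras.
\emph{Acta Math.}, 192:111--117, 2004.

\bibitem{OzawaWA} N.~Ozawa.
Weak amenability of hyperbolic groups.
\emph{Groups Geom. Dyn.}, 2:271--280, 2008.

\bibitem{OzawaExample} N.~Ozawa.
An example of a solid von Neumann algebra.
\emph{Hokkaido Math. J.}, 38:557--561, 2009.

\bibitem{OzawaPopa} N.~Ozawa and S.~Popa.
On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra.
\emph{Ann. of Math.}, 172:713--749, 2010.

\bibitem{Pedersen} G.~K. Pedersen.
\emph{C*-algebras and their automorphism groups}.
Academic Press, 1979.

\bibitem{Pisier95} G.~Pisier.
Projections from a von Neumann algebra onto a subalgebra.
\emph{Bull. Soc. Math. France}, 123:139--153, 1995.

\bibitem{PisierBook} G.~Pisier.
\emph{Tensor products of C*-algebras and operator spaces: the Connes-Kirchberg problem}.
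Cambridge University Press, 2020.

\bibitem{Powers} R.~T. Powers.
Simplicity of the C*-algebra associated with the free group on two generators.
\emph{Duke Math. J.}, 42:151--156, 1975.

\bibitem{Russell} T.~B. Russell.
Characterizations of ordered self-adjoint operator spaces.
arXiv preprint, 2015 (revised version).

\bibitem{Skandalis} G.~Skandalis.
Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J.~Cuntz).
\emph{$K$-Theory}, 1:549--573, 1988.

\bibitem{Takesaki} M.~Takesaki.
\emph{Theory of operator algebras I--III}.
Springer, 2002--2003.

\bibitem{Woronowicz} S.~L. Woronowicz.
Selfpolar forms and their applications to the C*-algebra theory.
\emph{Rep. Math. Phys.}, 6:487--495, 1974.

\end{thebibliography}

\end{document}
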